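\documentclass[a4paper,11pt]{article}
\usepackage[textwidth=16cm,textheight=24cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Vv}{\mathcal V}
\newcommand{\Nn}{\mathcal N}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{assumption}{Assumption}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\title{On the resolution limit in statistical Calder\'on problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Dirichlet-to-Neumann map of a conductivity in $\RR^d$ is observed in Gaussian noise of level $\eps=e^{-L}$. Mandache's counting argument bounds the information in such data by $O(L^{2d-1})$, whereas linearisation at a constant conductivity suggests $L^{d+1}$. We prove that $2d-1$ is the true exponent. We then prove a converse to the counting argument. In a known medium with a generic, arbitrarily weak texture, models of entropy below $L^{2d-1-\eta}$ that satisfy mild regularity conditions can be recovered globally, at any bounded contrast. For $n$ voxels the Lipschitz stability constant is $\exp(n^{1/(2d-2)+o(1)})$, and no medium admits a smaller exponent. In three dimensions the posterior distribution therefore resolves $L^{4-\eta}$ voxels at the rate $\eps^{1-o(1)}$, while the corresponding limit at a homogeneous medium is $O(L^3)$.
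\end{abstract}

\tableofcontents

\section{Introduction}

Let $D\subset\RR^d$, $d\ge2$, be a smooth bounded domain. Fix non-empty open sets $D_0\Subset D_1\Subset D$ and a number $M\ge1$. We consider conductivities in
\[
\Gamma=\{\gamma\in L^\infty(D):\ 1/10\le\gamma\le M+3,\ \gamma=1\text{ on }D\setminus D_1\}.
\]
A boundary voltage $f$ produces the potential $u=u_{\gamma,f}$ solving
\begin{equation}\label{pde}
\nabla\cdot(\gamma\nabla u)=0\ \text{ in }D,\qquad u=f\ \text{ on }\partial D.
\end{equation}
The Dirichlet-to-Neumann map is $\Lambda_\gamma f=\partial_\nu u_{\gamma,f}$, and we put $\tilde\Lambda_\gamma=\Lambda_\gamma-\Lambda_1$. Distances between such maps are measured in the Hilbert--Schmidt space $\HH_r$ of \cite{AN}, recalled in Section \ref{sec:model}. Throughout,
\[
L=\log(1/\eps),
\]
and $\Nn(S,\norm\cdot,\eps)$ is the least number of $\eps$-balls that cover $S$.

Calder\'on \cite{Ca} asked whether $\Lambda_\gamma$ determines $\gamma$. For smooth conductivities it does \cite{SU,Na}, with a logarithmic modulus of continuity \cite{Al}. Mandache \cite{Ma} showed by counting that the logarithm cannot be avoided. The possible data have $\eps$-entropy $O(L^{2d-1})$, so a larger family of conductivities contains two members with almost the same data. Abraham and Nickl \cite{AN} proved that a Bayesian procedure recovers $\gamma$ from noisy data at a logarithmic rate, and their minimax lower bound inherits Mandache's exponent. They also suggested piecewise constant models as a source of faster rates. For such models Alessandrini and Vessella \cite{AV} proved Lipschitz stability, and Bohr \cite{Bo} obtained a Bernstein--von Mises theorem when the number $n$ of pieces is fixed. Rondi \cite{Ro} used the same count to show that the Lipschitz constant is at least $\exp(cn^{1/(2d-1)})$.

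For $d\ge3$ there is good reason to suspect that the count is wasteful. It treats the kernel of $\tilde\Lambda_\gamma$ as a free function of $2d-2$ variables, although $\gamma$ depends on only $d$. Sarieddine and Jimenez \cite{SJ} showed that the linearisation at $\gamma=1$ has only about $L^d$ singular values above $\eps$. They placed the entropy of the non-linear data between $cL^{d+1}$ and $CL^{2d-1}$. Our first theorem shows that the upper exponent is the correct one, even for smooth conductivities close to $1$.

\begin{theorem}\label{thm:entropy}
Let $\alpha\in\mathbb N$ and $0<\delta\le1/4$. Let $\Gamma'\subset\Gamma$ contain every $\gamma$ with $\gamma-1\in C_c^\infty(D_0)$ and $\norm{\gamma-1}_{C^\alpha}\le\delta$. Then, for all small $\eps$,
\[
\frac{cL^{2d-1}}{(\log L)^{d-2}}\le\log\Nn\big(\{\tilde\Lambda_\gamma:\gamma\in\Gamma'\},\norm\cdot_{\HH_r},\eps\big)\le CL^{2d-1}.
\]
\end{theorem}

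Our main result is that in a generic medium all this information can be used for imaging. We write
\begin{equation}\label{medium}
\gamma_h=1+\tau(g+h).
\end{equation}
The unknown $h$ is \emph{admissible}, meaning that it is measurable, vanishes outside $D_0$ and satisfies $-1/2\le h\le M$. The \emph{medium} $(\tau,g)$ is known. It consists of a contrast factor $\tau\in[1/2,1]$ and a texture $g$, which vanishes outside $D_1$ and has $\norm g_\infty\le1/4$. Genericity refers to a law $\QQ$ described in Section \ref{sec:model}. For example, $\tau$ may be uniform and $g$ a cut-off Whittle--Mat\'ern field, of arbitrarily high finite smoothness, conditioned to be as small as we please. The law $\QQ$ depends neither on the noise level nor on the model for $h$.

Divide a fixed cube in $D_0$ into $n$ congruent cubes, called voxels. Let $\Ff_n$ be the set of admissible functions that are constant on each voxel and vanish elsewhere. The global stability constant at $h_0\in\Ff_n$ is
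\[
S_n(h_0)=\sup_{h\in\Ff_n,\ h\ne h_0}\frac{\norm{h-h_0}_\infty}{\norm{\Lambda_{\gamma_h}-\Lambda_{\gamma_{h_0}}}_{\HH_r}}.
\]

\begin{theorem}\label{thm:voxel}
\begin{enumerate}
\item[A.] For every $A\ge1$, all large $n$ and every $h_0\in\Ff_n$, with $\QQ$-probability at least $1-n^{-A}$,
\[
S_n(h_0)\le\exp\big(n^{1/(2d-2)}(\log n)^{5/2}\big).
\]
\item[B.] For every medium and every $h_0$ in the interior of $\Ff_n$, $S_n(h_0)\ge c\exp(cn^{1/(2d-2)})$.
\item[C.] If $g=0$, then $S_n(0)\ge c\exp(cn^{1/d})$.
\end{enumerate}
\end{theorem}

Parts B and C are dimension counts in the spirit of \cite{Ro,SJ}. The substance is part A, which holds at arbitrary contrast $M$ and against all competitors $h$. For $d\ge3$ it says that heterogeneity makes the problem better conditioned. In three dimensions, with $N$ voxels to a side, the constant is at least $e^{cN}$ at the homogeneous medium and is $\exp(N^{3/4+o(1)})$ at a generic one.

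Part A is a case of Theorem \ref{thm:main}, in which voxels are replaced by an entropy condition. Section \ref{sec:bayes} derives the statistical consequences. Up to a factor $L^{o(1)}$, the data resolve $L^{2d-2}$ real-valued voxels or $L^{2d-1}$ two-valued voxels, and no more. For $d\ge3$ the rate $\eps^{1-o(1)}$ also holds on some infinite-dimensional classes of compactly supported, non-analytic functions.

Section \ref{sec:model} describes the noise and the media and states the general stability theorem. Section \ref{sec:bayes} treats estimation. Section \ref{sec:remarks} discusses related ideas and the scope of the results. The proofs are in Section \ref{sec:proofs}, with two elementary lemmas in the appendix.

\section{Noise model and textured media}\label{sec:model}

Fix $r\in\RR$. Let $\HH_r$ be the real Hilbert space of Hilbert--Schmidt operators from $H^r(\partial D)/\RR$ to the functions of mean zero in $L^2(\partial D)$. We identify an operator $T$ with the bilinear form $T(f,f')=\int_{\partial D}(Tf)f'$, extended bilinearly to complex functions. As in \cite{AN}, the observation is
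\begin{equation}\label{data}
Y=\tilde\Lambda_{\gamma_h}+\eps\mathbb W,
\end{equation}
where $\mathbb W$ is Gaussian white noise on $\HH_r$. For a given medium, the law of $Y$ is denoted by $P_\eps^h$.

\begin{assumption}\label{ass}
Let $\mu$ be a centred Gaussian Borel measure on the space of $C^1$ functions on $\RR^d$ that vanish outside $D_1$. Its reproducing kernel Hilbert space $\mathcal H$ contains $C_c^\infty(D_0)$, and for some integer $\alpha\ge2$,
\[
\norm\varphi_{\mathcal H}\le C\norm\varphi_{C^\alpha},\qquad\varphi\in C_c^\infty(D_0).
\]
Fix $0<\delta\le1/4$. Under $\QQ$, the variable $\tau$ is uniform on $[1/2,1]$, and $g$ is independent of $\tau$ with law $\mu(\,\cdot\mid\norm g_\infty\le\delta)$.
\end{assumption}

The conditioning event has positive probability because $\mu$ is centred. An example of $\mu$ is the Gaussian process used in \cite{AN}, before rescaling. This is a Whittle--Mat\'ern field with reproducing kernel space $H^\alpha(D)$, $\alpha>1+d/2$, multiplied by a cutoff in $C_c^\infty(D_1)$ that equals $1$ on $D_0$.

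Write $\TV(v)$ for the total variation of a function $v$. In the next theorem, $\Vv$ should be thought of as the set of normalised differences $h-h_0$ in a model.

\begin{theorem}\label{thm:main}
For every $A\ge1$ there are $c,R_0>0$ such that the following holds for $R\ge R_0$. Let $h_0$ be admissible with $\TV(h_0)\le R^A$. Let $\Vv$ be a set of functions vanishing outside $D_0$, such that:
\begin{enumerate}
\item[(i)] each $v\in\Vv$ has $\norm v_\infty\le1$ and $\TV(v)\le R^A$;
\item[(ii)] for each $v\in\Vv$, one of $\pm v$ is at least $1/2$ on some ball of radius $R^{-A}$ in $D_0$;
\item[(iii)] $\log\Nn(\Vv,\norm\cdot_\infty,e^{-R})\le cR^{2d-1}/(\log R)^{5d-6}$.
\end{enumerate}
Then, with $\QQ$-probability at least $1-R^{-A}$,
\begin{equation}\label{stab}
\norm{\Lambda_{\gamma_{h_0+\lambda v}}-\Lambda_{\gamma_{h_0}}}_{\HH_r}\ge e^{-R}\lambda
\end{equation}
for all $v\in\Vv$ and all $\lambda>0$ such that $h_0+\lambda v$ is admissible.
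\end{theorem}

\section{The Bayesian approach at the resolution limit}\label{sec:bayes}

\subsection{Models and priors}

Fix $\eta>0$ and let $\Ff$ be one of the following models.
\begin{enumerate}
\item[(a)] \emph{Voxels:} $\Ff=\Ff_n$, with $n\le L^{2d-2-\eta}$.
\item[(b)] \emph{Two phases:} $\Ff=\Ff_n^{(2)}$, the elements of $\Ff_n$ with values in $\{0,M\}$, with $n\le L^{2d-1-\eta}$.
\item[(c)] \emph{A Gevrey class:} $d\ge3$, $d/(2d-2)<s<1$, and $\Ff$ consists of the admissible $h\in C_c^\infty(D_0)$ whose Fourier transforms satisfy $|\hat h(\xi)|\le Me^{-|\xi|^s}$.
\end{enumerate}
Let $\Pi=\Pi_\eps$ be a prior on $\Ff$ such that
\begin{equation}\label{mass}
\Pi(\norm{h-h_0}_\infty\le\eps)\ge e^{-L^{2d}}\qquad\text{for all }h_0\in\Ff.
\end{equation}
For small $\eps$ the uniform prior has this property in (a) and (b). In (c) one can take the uniform prior on a minimal $\eps$-net. We write $\Pi(\,\cdot\mid Y)$ for the posterior in the model \eqref{data}.

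\subsection{Posterior contraction and its optimality}

\begin{theorem}\label{thm:post}
In each of the cases (a)--(c) there is $\varsigma<1$ with the following property. For every $h_0\in\Ff$ and all small $\eps$, outside a set of media of $\QQ$-probability at most $1/L$,
\[
P_\eps^{h_0}\Big(\Pi\big(\norm{h-h_0}_\infty>\eps e^{2L^\varsigma}\mid Y\big)>e^{-L^{2d}}\Big)\le C/L.
\]
In particular the posterior mean has supremum-norm error at most $\eps^{1-o(1)}$ with probability tending to one. In case (b) the posterior concentrates on the single point $h_0$.
\end{theorem}

The exponents in (a) and (b) cannot be increased in any medium. At a homogeneous medium the conclusion in (a) already fails beyond the exponent $d$.

\begin{theorem}\label{thm:lower}
Let the medium and the estimator $\hat h(Y)$ be arbitrary. Both may depend on $\eps$.
\begin{enumerate}
\item[A.] If $n/L^{2d-2}\to\infty$ and $h$ is uniform on $\Ff_n$, then $\Pr(\norm{\hat h-h}_\infty\le\eps^\kappa)\to0$ for every $\kappa>0$.
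\item[B.] If $n/L^{2d-1}\to\infty$ and $h$ is uniform on $\Ff_n^{(2)}$, then $\Pr(\hat h=h)\to0$.
\item[C.] If $g=0$ and $n/L^d\to\infty$, there is $h_1\in\Ff_n$ with $\norm{h_1}_\infty=\eps^{2/3}$ such that the total variation distance between $P_\eps^0$ and $P_\eps^{h_1}$ tends to zero.
\end{enumerate}
\end{theorem}

\section{Concluding remarks}\label{sec:remarks}

\begin{remark}[Related ideas]
A known pattern can shift high frequencies of an object into the observable band. This is the principle of structured illumination microscopy \cite{Gu}. Disorder is known to improve the refocusing of waves \cite{BPZ}, and acousto-electric tomography \cite{ABCTF} uses a sequence of known interior perturbations. Here there is one static medium and one Dirichlet-to-Neumann map, and the overdeterminacy of that map separates the shifted bands.

The proof of Theorem \ref{thm:main} combines a small ball estimate with a covering argument, as do the generic embedding theorems of \cite{SYC}. Uniqueness from finitely many random boundary measurements is studied in \cite{APSS}. In our setting the randomness is in the medium.
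\end{remark}

\begin{remark}[Scope]
Theorems \ref{thm:voxel}A, \ref{thm:main} and \ref{thm:post} require the medium to be known, and the exceptional set of media may depend on $h_0$. By Fubini's theorem, under any prior they hold in most media for most $h_0$. They do not bound the worst case over $h_0$ in a fixed medium, and they make no assertion for $g=0$. The proof uses the additive form of \eqref{medium}.

A Sobolev ball has too much entropy for Theorem \ref{thm:main}, so we do not determine the minimax exponent for the classes in \cite{AN}. We have not optimised the powers of $\log L$ and $\log n$, and we make no claim about the cost of computing the posterior.
\end{remark}

\section{Proofs}\label{sec:proofs}

The proof of Theorem \ref{thm:main} has three stages. We first construct a conductivity close to $1$ whose linearisation has about $\ell^{2d-2}$ singular values above $e^{-C\ell}$. This gives Theorem \ref{thm:entropy}. Analytic continuation of a Gram determinant then transfers most of these singular values to a typical medium, whatever $h_0$ may be. Finally, we show that the data of $h_0$ and of a given competitor are very unlikely to be close. For this we add a rapid oscillation to $g$. Its homogenised effect is inversely proportional to the local conductivity, so it can be cancelled for the competitor while remaining visible for $h_0$.

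The constants $c,C>0$ may change from line to line. They depend only on the fixed data: the domains, the cube, $r,M,\mu,\delta$ and the exponents in the statements.

\subsection{Low rank approximation and forward estimates}

Fix an open set $D_2$ with $D_1\Subset D_2\Subset D$. For smooth boundary data and for bilinear forms $T$ put
\[
|f|_\star=\norm{\nabla u_{1,f}}_{L^2(D_2)},\qquad\norm T_\star=\sup\{|T(f,f')|:|f|_\star,|f'|_\star\le1\}.
\]

\begin{lemma}\label{lem:forward}
\begin{enumerate}
\item[a.] We have $\norm T_{\HH_r}\le C\norm T_\star$. For each $k\ge1$ there is an orthogonal projection $\pi_k$ in $\HH_r$, of rank at most $Ck^{2d-2}$, with $\norm{T-\pi_kT}_{\HH_r}\le e^{-k}\norm T_\star$.
\item[b.] The map $\gamma\mapsto\tilde\Lambda_\gamma$ extends holomorphically to the complex $\gamma$ that equal $1$ outside $D_1$ and are within $1/40$ of $\Gamma$ in $L^\infty$. On this set the map and each of its derivatives are bounded for $\norm\cdot_\star$. Moreover
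\begin{equation}\label{deriv}
\Lambda'_\gamma[w](f,f')=\int w\nabla u_{\gamma,f}\cdot\nabla u_{\gamma,f'},\qquad
\tfrac12\Lambda''_\gamma[w,w](f,f')=\int w\nabla\dot u\cdot\nabla u_{\gamma,f'},
\end{equation}
where $\dot u\in H_0^1(D)$ solves $\nabla\cdot(\gamma\nabla\dot u+w\nabla u_{\gamma,f})=0$.
\item[c.] There is $\beta\in(0,1)$ such that the following holds for $\gamma\in\Gamma$. If $w$ vanishes outside $D_1$ and $\norm w_\infty\le1$, then $\norm{\Lambda'_\gamma[w]}_\star\le C\norm w_{L^1}^\beta$. If $\TV(\gamma)\le B$, $B\ge1$ and $|f|_\star\le1$, then each of the fields $F=\nabla u_{\gamma,f}$ and $F=\gamma^{-1}\nabla u_{\gamma,f}$ satisfies
\[
\norm{F(\cdot+y)-F}_{L^2(D_0)}\le C(B|y|)^\beta,\qquad|y|\le c.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Cover $\overline{D_2}$ by finitely many small balls and expand $u_{1,f}$ in harmonic polynomials on each. The harmonic polynomials of degree at most $k$ form a space of dimension $O(k^{d-1})$. By interior estimates, the map $f\mapsto\nabla u_{1,f}|_{D_2}$ therefore has singular values at most $C\exp(-cj^{1/(d-1)})$, whether its domain is $H^r/\RR$ or $L^2/\RR$. In the two corresponding singular bases, the $(i,j)$ entry of $T$ is at most
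\[
C\norm T_\star\exp(-ci^{1/(d-1)}-cj^{1/(d-1)}).
\]
Let $\pi_k$ keep the entries with $i,j\le Ck^{d-1}$.

(b) Suppose $\operatorname{Re}\gamma>1/20$ and $|\gamma|<M+4$. The Lax--Milgram lemma gives $\norm{u_{\gamma,f}-u_{1,f}}_{H_0^1}\le C|f|_\star$, and a Neumann series gives holomorphic dependence on $\gamma$. Now use Cauchy's estimates and the identity
\[
(\Lambda_{\gamma+w}-\Lambda_\gamma)(f,f')=\int w\nabla u_{\gamma+w,f}\cdot\nabla u_{\gamma,f'}.
\]

(c) Let $u=u_{\gamma,f}$. By Meyers' theorem \cite{Me} there is $p>2$, depending only on $d$ and the ellipticity bounds, such that $\norm{\nabla u}_{L^p(D')}\le C\norm{\nabla u}_{L^2(D_2)}$ for $D'\Subset D_2$. The first claim follows by H\"older's inequality. Denote translation by a subscript $y$. Then
\[
\nabla\cdot\big(\gamma\nabla(u_y-u)\big)=-\nabla\cdot\big((\gamma_y-\gamma)\nabla u_y\big),\qquad\norm{\gamma_y-\gamma}_{L^1}\le B|y|.
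\]
Caccioppoli's inequality and the $L^p$ bound give the claim for $\nabla u$. One more use of H\"older's inequality gives it for $\gamma^{-1}\nabla u$.
\end{proof}

\subsection{A conductivity with many large singular values}

\begin{proposition}\label{prop:rank}
For every large integer $\ell$ there is an even integer $m\asymp\ell^{2d-2}/(\log\ell)^{d-2}$ with the following property. Let $B(x_0,3\rho)\subset D_0$, $\rho\le1/2$. There are a real $b\in C_c^\infty(B(x_0,3\rho))$ and functions $\chi_1,\dots,\chi_m\in C_c^\infty(B(x_0,\rho))$, with disjoint supports and values in $[0,1]$, such that
\[
\norm b_\infty\le e^{-\ell},\qquad\norm b_{C^\alpha}\le\rho^{-\alpha}e^{-\ell},\qquad\norm{\chi_i}_{C^\alpha}\le(\ell/\rho)^C,
\]
and
\begin{equation}\label{rank}
\Big\|\Lambda'_{1+b}\Big[\sum_{i=1}^m z_i\chi_i^2\Big]\Big\|_{\HH_r}\ge\rho^{C\ell}|z|,\qquad z\in\RR^m.
\end{equation}
\end{proposition}

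The function $b$ will be a cut-off sum of plane waves, which we probe with the harmonic exponentials of \cite{Ca}. For $\xi\ne0$ let $\mathbb S_\xi$ be the unit sphere of $\xi^\perp$, with its uniform probability measure $d\theta$. Set
\[
\zeta_\theta=\tfrac12(\xi+i|\xi|\theta),\qquad\theta\in\mathbb S_\xi.
\]
Then $\zeta_\theta\cdot\zeta_\theta=0$, $\zeta_\theta+\zeta_{-\theta}=\xi$ and $\zeta_\theta\cdot\zeta_{-\theta}=|\xi|^2/2$. At a constant conductivity, every $\theta$ yields the same information. The next lemma uses this spare variable to tell the plane waves apart.

For $d\ge3$, let $k$ be the largest even integer not exceeding $\ell/\log\ell$. With a small $c_0=c_0(d)$ and a large constant $A_1$, put
\begin{equation}\label{N}
N=c_0\ell k^{(d-2)/d},\qquad\mathcal J=\{j\in\ZZ^d:A_1\le|j|\le2N/\ell\}.
\end{equation}

\begin{lemma}\label{lem:demod}
Let $d\ge3$, let $A_1\ge C(d)$ and let $\ell$ be large. There are $\omega_j\in\ell j+[0,N^{-d}]^d$, $j\in\mathcal J$, such that the vectors in $\Omega=\{\pm\omega_j:j\in\mathcal J\}$ are distinct and the following holds. For every $j\in\mathcal J$ and $\xi\in\{1,\dots,\ell\}^d$ there is a real even function $\varphi$ on $\mathbb S_\xi$ with $\int\varphi\,d\theta=0$, $\norm\varphi_{L^2}\le e^{C(d)\ell}$ and
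\begin{equation}\label{demod}
\int_{\mathbb S_\xi}\frac{|\omega|^2\varphi(\theta)}{|\omega|^2+2\zeta_\theta\cdot\omega}\,d\theta=
\begin{cases}1,&\omega=\omega_j,\\0,&\omega\in\Omega\setminus\{\omega_j\}.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Choose the $\omega_j$ independently and uniformly in their cubes. Fix $j$ and $\xi$, and condition on all $\omega_i$ with $i\ne j$. As in the usual treatment of random matrices with independent rows \cite{RV}, we show that the conditions at $\pm\omega_j$ are quantitatively independent of the others.

\emph{Step 1: coordinates.} Identify $\xi^\perp$ with $\RR^{d-1}$. For real even $\varphi$ let
\[
F_\varphi(p)=\int\frac{\varphi(\theta)}{1+i\theta\cdot p}\,d\theta.
\]
This function is even, holomorphic for $p\in\mathbb C^{d-1}$ with $|p|<1$, and real for real $p$. Write $y=|\xi|\omega/|\omega|^2=(y_1,y')$, where $y_1$ is the component along $\xi$. For $\omega\in\Omega$ we have $|y|\le2\sqrt d/A_1$. The integrals in \eqref{demod} at $\omega$ and at $-\omega$ are
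\begin{equation}\label{ps}
\frac{F_\varphi(p)}{1+y_1}\quad\text{and}\quad\frac{F_\varphi(sp)}{1-y_1},\qquad\text{where }p=\frac{y'}{1+y_1},\quad s=\frac{1+y_1}{1-y_1}.
\end{equation}

\emph{Step 2: two test functions.} Let $\mathcal P_k$ consist of the restrictions to $\mathbb S_\xi$ of real homogeneous polynomials of degree $k$. Then $\mathcal P_0\subset\mathcal P_2\subset\cdots$ and $\dim\mathcal P_k=\binom{k+d-2}{d-2}$. We have $|\mathcal J|\le(5c_0)^dk^{d-2}$. So if $c_0$ is small, both $\mathcal P_k$ and its orthogonal complement in $\mathcal P_{2k}$ have dimension at least $2|\mathcal J|$.

We can therefore choose $\varphi_1$ in the first space and $\varphi_2$ in the second, with unit $L^2$ norm and mean zero, such that the integrals \eqref{demod} vanish at $\pm\omega_i$ for all $i\ne j$. Write $F_1,F_2$ for $F_{\varphi_1},F_{\varphi_2}$, and let $F_{1,k}$ be the homogeneous part of $F_1$ of degree $k$. By orthogonality and evenness, the Taylor series of $F_2$ has no term of degree at most $k$.

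Write $\varphi_1=\sum_{|\nu|=k}a_\nu\theta^\nu$. A polynomial of degree $k$ with bounded $L^2$ norm on the unit ball has $\sum|a_\nu|\le C^k$, as one sees by expanding it in Legendre polynomials on an inscribed cube. Since $1=\sum a_\nu\int\varphi_1\theta^\nu$, some moment $\int\varphi_1\theta^\nu$ has modulus at least $C^{-k}$. Hence so does some coefficient of $F_{1,k}$. The same argument in degree $2k$ applies to $F_2$.

Let $\epsilon_d=1/(12\sqrt d)$. By Cauchy's estimates, both $|F_{1,k}|$ and $|F_2|$ have supremum at least $e^{-Ck}$ on the polydisc $\{|p_i|\le\epsilon_d\}$. Both are at most $2$ for $|p|\le1/2$. Lemma \ref{lem:cartan} now gives a point $p^*\in[-\epsilon_d,\epsilon_d]^{d-1}$ at which both are at least $e^{-Ck}$.

\emph{Step 3: a determinant.} Put
\[
\Delta(p,s)=F_1(p)F_2(sp)-F_2(p)F_1(sp).
\]
This is holomorphic and bounded by $8$ for $|p_i|<2\epsilon_d$, $|s|<3$. The coefficient of $s^k$ is $-F_2(p)F_{1,k}(p)$, so $\max_{|s|=1}|\Delta(p^*,s)|\ge e^{-Ck}$.

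Let $(p,s)$ now be the point associated with $\omega_j$ by \eqref{ps}. It lies in $[-\epsilon_d,\epsilon_d]^{d-1}\times[-2,2]$ if $A_1$ is large. Its density is at most $\ell^{C(d)}$. Indeed, $N\le\ell^2$, the map $\omega\mapsto y$ is injective with Jacobian at least $(3N)^{-2d}$ in modulus, and $y\mapsto(p,s)$ is a fixed diffeomorphism near $0$. By Lemma \ref{lem:cartan},
\[
|\Delta(p,s)|\ge\ell^{-Ck}\ge e^{-C\ell}
\]
except with probability $\ell^{-2d-1}$. When this bound holds, the function
\[
\varphi=(1+y_1)\frac{F_2(sp)\varphi_1-F_1(sp)\varphi_2}{\Delta(p,s)}
\]
has the required properties. There are at most $(5N)^d\le5^d\ell^{2d}$ pairs $(j,\xi)$, so a union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rank}]
We use the coordinates $(x-x_0)/\rho$, in which the domain contains the ball $B_3$ of radius $3$ about the origin. Suppose first that $d\ge3$. Choose a cutoff $\chi\in C_c^\infty(B_2)$, equal to $1$ on $B_1$, with
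\[
|\partial^\nu\chi|\le(C\ell)^{|\nu|},\qquad|\nu|\le3\ell.
\]
Such a cutoff is obtained by convolving an indicator function with $3\ell$ mollifiers of width $c/\ell$. With $\Omega$ from Lemma \ref{lem:demod}, set
\[
b=tb_0,\qquad b_0=\chi\sum_{\omega\in\Omega}e^{i\omega\cdot x},\qquad t=e^{-A_2\ell}.
\]
We choose the constants $A_1,A_2,A_3$ large, in this order. The bounds on $b$ hold as soon as $A_2\ge2$.

For $\zeta\cdot\zeta=0$ and $|\zeta|\le2A_1\ell$, let $P_\zeta$ be the Taylor polynomial of $e^{i\zeta\cdot x}$ of degree $A_3\ell$. It is harmonic, and for large $A_3$ it is within $t^2$ of $e^{i\zeta\cdot x}$ in $C^1(B_3)$. Let $u_\zeta$ solve \eqref{pde} with conductivity $1+b$ and boundary value $P_\zeta$.

We shall use the following standard consequence of the energy estimate, Sobolev's inequality and interior regularity. If $v$ has zero boundary values and $\nabla\cdot((1+b)\nabla v)=F$ is supported in $B_2$, then
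\begin{equation}\label{reg}
\norm{\nabla v}_{L^\infty(B_1)}\le C(d)\norm F_\infty.
\end{equation}

\emph{Step 1: expansion of the solutions.} In Steps 1 and 2, $C$ depends only on $d$. Let $\xi\in\{1,\dots,\ell\}^d$ and $\zeta=\zeta_\theta$. With $\mathsf D=-i\nabla$, define
\[
q_\omega=|\omega|^2+2\zeta\cdot\omega,\qquad
\mathsf B_\omega=-\frac{2(\zeta+\omega)\cdot\mathsf D+\mathsf D\cdot\mathsf D}{q_\omega},\qquad
r_{\omega,\theta}=-\frac1{q_\omega}\sum_{j=0}^{\ell-1}\mathsf B_\omega^j\,\zeta\cdot(\omega+\mathsf D)\chi.
\]
The function $w=\sum_\omega e^{i(\zeta+\omega)\cdot x}r_{\omega,\theta}$ is supported in $B_2$ and satisfies
\[
\Delta w+\nabla b_0\cdot\nabla e^{i\zeta\cdot x}=-\sum_\omega e^{i(\zeta+\omega)\cdot x}\,\mathsf B_\omega^\ell\,\zeta\cdot(\omega+\mathsf D)\chi.
\]
We have $|\omega|\ge A_1\ell/2$ and $|q_\omega|\ge|\omega|^2/2$. By the bounds on $\chi$, each factor $\mathsf B_\omega$ contributes at most $C/A_1$. Applying \eqref{reg} to $u_\zeta-P_\zeta-tw$ gives
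\begin{equation}\label{expand}
\nabla u_\zeta=\nabla(e^{i\zeta\cdot x}+tw)+O(t\epsilon_\ell)\quad\text{on }B_1,\qquad\epsilon_\ell=e^{C\ell}\big(t+(C/A_1)^\ell\big).
\end{equation}
On $B_1$ the amplitudes are constant:
\begin{equation}\label{amp}
r_{\omega,\theta}=-\frac{\zeta_\theta\cdot\omega}{q_\omega}=\frac12\Big(\frac{|\omega|^2}{|\omega|^2+2\zeta_\theta\cdot\omega}-1\Big).
\end{equation}

\emph{Step 2: high frequencies.} Note that $2(\zeta_\theta+\omega)\cdot\zeta_{-\theta}=|\xi+\omega|^2-q_\omega$. Multiplying the expansions \eqref{expand} for $\pm\theta$, and enlarging $C$ in $\epsilon_\ell$, we obtain on $B_1$
\[
\nabla u_{\zeta_\theta}\cdot\nabla u_{\zeta_{-\theta}}=-\frac{e^{i\xi\cdot x}}2\Big(|\xi|^2+t\sum_{\omega\in\Omega}e^{i\omega\cdot x}\big[|\xi+\omega|^2(r_{\omega,\theta}+r_{\omega,-\theta})+\xi\cdot\omega\big]\Big)+O(t\epsilon_\ell).
\]
Every $\eta\in\ZZ^d$ with $2A_1\ell\le|\eta|\le N$ can be written as $\eta=\ell j+\xi$, with $j\in\mathcal J$ and $\xi\in\{1,\dots,\ell\}^d$. Integrate the last display against the corresponding $\varphi$ from Lemma \ref{lem:demod}. The terms that do not depend on $\theta$ vanish. By \eqref{demod} and \eqref{amp}, only $\omega_j$ remains:
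\[
-\frac2{t|\xi+\omega_j|^2}\int\varphi(\theta)\,\nabla u_{\zeta_\theta}\cdot\nabla u_{\zeta_{-\theta}}\,d\theta=e^{i(\xi+\omega_j)\cdot x}+O(e^{C\ell}\epsilon_\ell).
\]
For large $A_1$ and $A_2$, the right side is $e^{i\eta\cdot x}+O(N^{-d})$ on $B_1$.

\emph{Step 3: low frequencies.} If $\eta\in\ZZ^d$ and $0<|\eta|<2A_1\ell$, take $\xi=\eta$ and any $\theta$. Applying \eqref{reg} to $u_\zeta-P_\zeta$ gives
\[
-2|\eta|^{-2}\nabla u_{\zeta_\theta}\cdot\nabla u_{\zeta_{-\theta}}=e^{i\eta\cdot x}+O(te^{CA_1\ell})\quad\text{on }B_1.
\]
The error is $O(N^{-d})$ for large $A_2$. For $\eta=0$ use the boundary value $x_1$ in both factors. If $d=2$, take $b=0$ and $N=\ell$. Then $u_\zeta=P_\zeta$, and this step covers all $|\eta|\le N$.

\emph{Step 4: conclusion.} From now on $C$ may depend on $A_1,A_2,A_3$. The boundary values used above are polynomials of degree at most $C\ell$, with coefficients at most $e^{C\ell}$. In the original coordinates, their $H^r(\partial D)$ and $L^2(\partial D)$ norms are at most $\rho^{-C\ell}$. So \eqref{deriv} gives, for every bounded $h$ supported in $B_1$,
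\begin{equation}\label{fourier}
\Big|\int he^{i\eta\cdot x}\Big|\le\rho^{-C\ell}\norm{\Lambda'_{1+b}[h]}_{\HH_r}+CN^{-d}\norm h_{L^2},\qquad\eta\in\ZZ^d,\ |\eta|\le N.
\end{equation}
Let $\chi_1,\dots,\chi_m$, $m\asymp N^d$, be disjoint translates in $B_1$ of a fixed bump function rescaled to width $C_0/N$. If $C_0$ is large, every $h=\sum z_i\chi_i^2$ satisfies
\[
\norm{\nabla h}_{L^2}\le(N/2)\norm h_{L^2},\qquad\norm h_{L^2}\ge cN^{-d/2}|z|.
\]
The frequencies $|\eta|\le N$ then carry at least three quarters of the Parseval sum of $h$ on $[-\pi,\pi]^d$. Square \eqref{fourier} and sum over these frequencies. The error terms contribute $O(N^{-d})\norm h_{L^2}^2$ and can be absorbed. This proves \eqref{rank}, and \eqref{N} gives the size of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
By Lemma \ref{lem:forward}, the data lie within $\eps/2$ of a bounded subset of a space of dimension $CL^{2d-2}$. This gives the upper bound, as in \cite{Ma,SJ}.

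For the lower bound, fix a ball in $D_0$. Apply Proposition \ref{prop:rank} with $\ell=\lfloor cL\rfloor$, where $c$ is so small that the constant in \eqref{rank} is at least $\eps^{1/4}$. For small $\eps$, the conductivities
\[
\gamma^z=1+b+\sum z_i\chi_i^2,\qquad|z|\le\eps^{1/2},
\]
belong to $\Gamma'$. The bound on $\Lambda''$ gives
\[
\norm{\Lambda_{\gamma^z}-\Lambda_{\gamma^{z'}}}_{\HH_r}\ge(\eps^{1/4}-C\eps^{1/2})|z-z'|\ge\tfrac12\eps^{1/4}|z-z'|.
\]
The ball $\{|z|\le\eps^{1/2}\}$ contains at least $(\eps^{-1/4}/5)^m$ points that are $5\eps^{3/4}$-separated. Their data are more than $2\eps$ apart, so the entropy is at least $cmL$.
\end{proof}

\subsection{Singular values in a typical medium}

Fix $A$, $R$ and $h_0$ as in Theorem \ref{thm:main}. Put $\rho=R^{-A}/(3+\sqrt d)$, and let $\mathcal B$ be the family of balls $B(x_0,3\rho)\subset D_0$ with $x_0\in\rho\ZZ^d$. It has at most $CR^{Ad}$ members, and every ball of radius $R^{-A}$ in $D_0$ contains one of them.

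\begin{lemma}\label{lem:typical}
For each $\kappa>0$ there is $c_\kappa>0$ such that the following holds for large $R$. Apply Proposition \ref{prop:rank} to each ball of $\mathcal B$ with $\ell=\lfloor c_\kappa R/(\log R)^2\rfloor$, so that
\begin{equation}\label{m}
m\asymp R^{2d-2}/(\log R)^{5d-6}.
\end{equation}
Let $\mathcal R$ be the set of media for which, for every ball in $\mathcal B$, the map
\[
\RR^m\ni z\longmapsto\Lambda'_{\gamma_{h_0}}\Big[\sum z_i\chi_i^2\Big]\in\HH_r
\]
has at least $m/2$ singular values no smaller than $e^{-\kappa R}$. Then $\QQ(\mathcal R)\ge1-\frac12R^{-A}$.
\end{lemma}

\begin{proof}
Fix one ball, with its function $b$, and fix a texture $g$ with $\norm g_\infty\le3/10$. For $\tau$ in a fixed complex neighbourhood of $[0,1]$, put $\gamma(\tau)=1+b+\tau(g+h_0)$ and
\[
G(\tau)=\det\Big(\big\langle\Lambda'_{\gamma(\tau)}[\chi_i^2],\Lambda'_{\gamma(\tau)}[\chi_j^2]\big\rangle_{\HH_r}\Big)_{i,j\le m},
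\]
where the inner product is extended bilinearly. By Lemma \ref{lem:forward}, $G$ is holomorphic. Since $\norm{\sum z_i\chi_i^2}_\infty\le|z|$, the matrix has bounded operator norm, and so $|G|\le C^m$. By \eqref{rank}, $G(0)\ge\exp(-Cm\ell\log R)$. Lemma \ref{lem:cartan} therefore gives
\[
G(\tau)\ge\exp\big(-Cm\ell(\log R)^2\big)
\]
for all $\tau\in[0,1]$ outside a set of measure $R^{-A(d+1)-1}$.

For real $\tau$, $G(\tau)$ is the product of the squared singular values, each of which is at most $C$. Outside the exceptional set, at least half of the singular values are therefore at least $\exp(-C\ell(\log R)^2)$. This exceeds $e^{-\kappa R}$ if $c_\kappa$ is small.

It remains to remove $b$. For $\tau\in[1/2,1]$, $\gamma(\tau)$ is the conductivity $\gamma_{h_0}$ in the medium $(\tau,g+b/\tau)$. Let $g\sim\mu$. By the Cameron--Martin theorem \cite[Section 2.6]{GN}, the laws of $g$ and $g+b/\tau$ differ in total variation by at most
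\[
\norm{b/\tau}_{\mathcal H}\le C\rho^{-\alpha}e^{-\ell}.
\]
Also, $\norm{g+b/\tau}_\infty\le\delta$ implies $\norm g_\infty\le3/10$. The $\QQ$-probability of failure for this ball is thus at most $C(R^{-A(d+1)-1}+\rho^{-\alpha}e^{-\ell})$. Sum over $\mathcal B$.
\end{proof}

\subsection{Oscillating perturbations and small ball estimates}

The next lemma is a quantitative form, for rough backgrounds, of a familiar formula from small amplitude homogenisation \cite{Ta}. Let $\beta$ be as in Lemma \ref{lem:forward}c, and put $q=4+4/\beta$.

\begin{lemma}\label{lem:hom}
Let $B$ be large, and let $\gamma\in\Gamma$ have $\TV(\gamma)\le B$. Let $a\in C_c^\infty(D_0)$ satisfy $\norm a_\infty\le1$ and $\norm a_{C^2}\le B$. Put $K=B^q$ and $\psi=a\sum_{j=1}^d\cos(Kx_j)$. Then
\[
\Big\|\tfrac12\Lambda''_\gamma[\psi,\psi]+\Lambda'_\gamma\Big[\frac{a^2}{2\gamma}\Big]\Big\|_\star\le C/B.
\]
\end{lemma}

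\begin{proof}
Let $u=u_{\gamma,f}$ and $u'=u_{\gamma,f'}$, with $|f|_\star,|f'|_\star\le1$. Let $F,G,F'$ be the mollifications at scale $K^{-1/4}$ of $\nabla u$, $\gamma^{-1}\nabla u$ and $\nabla u'$. By Lemma \ref{lem:forward}c, the mollification errors in $L^2(D_0)$ are at most $C(BK^{-1/4})^\beta=C/B$. The $H^j(D_0)$ norms of these fields are at most $CK^{j/4}$, for $j=0,1,2$.

Set $v=-K^{-1}\sum_j\sin(Kx_j)aG_j\in H_0^1(D)$. Up to errors $O(1/B)$ in $L^2$,
\[
\nabla v=-\sum_j\cos(Kx_j)aG_je_j,\qquad\gamma\nabla v+\psi\nabla u=\sum_j\cos(Kx_j)\,a(F-F_je_j).
\]
The divergence of the last sum is $\sum_j\cos(Kx_j)\nabla\cdot(a(F-F_je_j))$. After one integration by parts, its $H^{-1}$ norm is at most $CK^{-1}\norm{aF}_{H^2}\le C/B$. By the energy estimate, the function $\dot u$ of \eqref{deriv}, with $w=\psi$, satisfies $\norm{\nabla(\dot u-v)}_{L^2}\le C/B$. Hence
\[
\tfrac12\Lambda''_\gamma[\psi,\psi](f,f')=-\sum_{i,j}\int\cos(Kx_i)\cos(Kx_j)\,a^2G_jF'_j+O(1/B).
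\]
Replacing $\cos(Kx_i)\cos(Kx_j)$ by its mean $\delta_{ij}/2$ costs at most $CK^{-1}\norm{a^2G_jF'_j}_{W^{1,1}}\le C/B$. What remains is
\[
-\tfrac12\int a^2\gamma^{-1}\nabla u\cdot\nabla u'+O(1/B).\qedhere
\]
\end{proof}

We now fix three scales,
\begin{equation}\label{scales}
t=e^{-R/8},\qquad\vartheta=t^{1/(3q\alpha+2)},\qquad\sigma=\vartheta^{\beta/8}.
\end{equation}
We use Lemma \ref{lem:typical} with the value of $\kappa$ for which $e^{-\kappa R}=\sigma$. Call a pair $(\lambda,v)\in(0,\infty)\times\Vv$ \emph{allowed} if $h_0+\lambda v$ is admissible. By condition (ii), this forces $\lambda\le2M+1$.

\begin{lemma}\label{lem:smallball}
Fix $\tau\in[1/2,1]$ and an allowed pair $(\lambda,v)$. Define
\[
Z(g)=\lambda^{-1}(\Lambda_{\gamma_{h_0+\lambda v}}-\Lambda_{\gamma_{h_0}}),\qquad
E=\{g:\norm g_\infty\le\delta,\ (\tau,g)\in\mathcal R,\ \norm{Z(g)}_{\HH_r}\le t^4\}.
\]
For large $R$ we have $\mu(E)\le e^{-c_1mR}$, with $c_1>0$ independent of $\tau,h_0,\lambda,v$ and $R$.
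\end{lemma}

\begin{proof}
Choose a ball $U=B(x_0,3\rho)\in\mathcal B$ on which $v$ has constant sign and $|v|\ge1/2$. Let $\chi_1,\dots,\chi_m$ be its bump functions. Given $g$, write $\gamma^z=1+\tau(g+h_0+zv)$, and define on $U$
\[
W_1(g)=\Big(\frac{2\gamma^0\gamma^\lambda}{\tau|v|}\Big)^{1/2},\qquad W_2(g)=\frac{W_1(g)^2}{2\gamma^\lambda}.
\]
For $\norm g_\infty\le3/10$ these functions are uniformly bounded, and they depend in a Lipschitz way on $g$ in the supremum norm. Their total variations on $U$ are at most $C(R^A+\norm g_{C^1})$.

\emph{Step 1: a random shift.} Realise $g\sim\mu$ as $g=g_1+\vartheta g_2$, where $g_1/\sqrt{1-\vartheta^2}$ and $g_2$ are independent with law $\mu$. Let
\[
\tilde E=\{(g_1,g_2):g_1+\vartheta g_2\in E,\ \norm{g_1}_{C^1}\le R^d,\ \norm{g_2}_{C^1}\le R^d\}.
\]
By Fernique's theorem,
\begin{equation}\label{fern}
\mu(E)\le\Pr(\tilde E)+Ce^{-cR^{2d}}.
\end{equation}
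If $\norm{g_1}_\infty\le3/10$, let $\tilde W_1,\tilde W_2$ be the mollifications at scale $\vartheta$ of $W_1(g_1),W_2(g_1)$, restricted to $B(x_0,\rho)$. Otherwise set them equal to zero. Let $X_1,\dots,X_m$ be uniform on $[0,1]$, independent of each other and of $(g_1,g_2)$. With $K=\vartheta^{-3q}$, define
\[
a=\tilde W_1\sum_iX_i\chi_i,\qquad\psi=a\sum_j\cos(Kx_j),\qquad w=\tilde W_2\sum_iX_i^2\chi_i^2,\qquad\Psi=t\psi+t^2w.
\]
The function $\Psi\in C_c^\infty(D_0)$ does not depend on $g_2$. It satisfies $\norm\Psi_\infty\le Ct$ and, by \eqref{scales},
\[
\norm{\Psi/(\tau\vartheta)}_{\mathcal H}\le R^Ct\vartheta^{-3q\alpha-1}\le1.
\]
The Cameron--Martin theorem and the Cauchy--Schwarz inequality give
\[
\Pr(g_2\in S)^2\le e^{\norm\varphi_{\mathcal H}^2}\Pr(g_2+\varphi\in S)
\]
for Borel sets $S$ and $\varphi\in\mathcal H$. Apply this conditionally on $(g_1,X)$ and use Jensen's inequality to obtain
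\begin{equation}\label{cm}
\Pr(\tilde E)^2\le e\Pr\big((g_1,g_2+\Psi/(\tau\vartheta))\in\tilde E\big).
\end{equation}

We bound the last probability conditionally on $(g_1,g_2)$, and may assume that the event occurs for some value of $X$. Then $\norm{g_1}_{C^1},\norm{g_2}_{C^1}\le2R^d$ and $\norm{g_1}_\infty,\norm g_\infty\le3/10$. Moreover $\Lambda'$ is Lipschitz and $Ct\le\sigma/2$. So, at the unshifted texture $g$,
\begin{equation}\label{halfrank}
z\mapsto\sum_iz_i\Lambda'_{\gamma^0}[\chi_i^2]\quad\text{has at least $m/2$ singular values}\ge\sigma/2.
\end{equation}

\emph{Step 2: the effect of the shift.} Let $a_*$ and $w_*$ be defined like $a$ and $w$, with $W_1(g),W_2(g)$ in place of $\tilde W_1,\tilde W_2$. All four functions are uniformly bounded, and
\[
\norm{a-a_*}_{L^1}+\norm{w-w_*}_{L^1}\le R^C\vartheta.
\]
Define $\mathcal E(z)$ by
\begin{equation}\label{E}
\Lambda_{\gamma^z+\Psi}=\Lambda_{\gamma^z}+t\Lambda'_{\gamma^z}[\psi]+t^2\Lambda'_{\gamma^z}\Big[w_*-\frac{a_*^2}{2\gamma^z}\Big]+t^2\mathcal E(z).
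\end{equation}
For $z\in I=[-1/20,\lambda+1/20]$ we have $\gamma^z\in\Gamma$ and $\TV(\gamma^z)\le R^C$. Taylor's formula, Lemma \ref{lem:hom} applied to $a/C$ with $B=\vartheta^{-3}$, and Lemma \ref{lem:forward}c give
\[
\norm{\mathcal E(z)}_\star\le C\big(t+\vartheta^3+(R^C\vartheta)^\beta\big)\le\sigma^4,\qquad z\in I.
\]
By Lemma \ref{lem:forward}b, $\mathcal E$ is holomorphic and uniformly bounded within a fixed complex distance of $I$. Hence $\norm{\mathcal E''}_\star\le C$ on $I$. Comparing $\mathcal E'$ with a difference quotient of step $\sigma^2$ gives $\norm{\mathcal E'}_\star\le C\sigma^2$ on $[0,\lambda]$. Thus, however small $\lambda$ is,
\[
\norm{\mathcal E(\lambda)-\mathcal E(0)}_\star\le C\sigma^2\lambda.
\]

The functions $W_1,W_2$ were chosen so that
\[
w_*-\frac{a_*^2}{2\gamma^\lambda}=0,\qquad w_*-\frac{a_*^2}{2\gamma^0}=\mp\lambda\sum_iX_i^2\chi_i^2,
\]
where $\pm$ is the sign of $v$ on $U$. Here we used that the $\chi_i$ have disjoint supports. Subtract \eqref{E} at $z=0$ from \eqref{E} at $z=\lambda$, and divide by $\lambda t^2$. Since $\psi$ is linear in $X$, we obtain
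\begin{equation}\label{quadratic}
t^{-2}Z(g+\Psi/\tau)=T_0+\sum_i\big(X_iT_i\pm X_i^2\Lambda'_{\gamma^0}[\chi_i^2]\big)+O(\sigma^2)\quad\text{in }\HH_r,
\end{equation}
where $T_0,\dots,T_m$ do not depend on $X$. The quadratic terms involve only the linearisation at $h_0$.

\emph{Step 3: conclusion.} On the event on the right of \eqref{cm}, the left side of \eqref{quadratic} has norm at most $t^2\le\sigma^2$. By \eqref{halfrank} and Lemma \ref{lem:quad}, this has conditional probability at most
\[
2(Cm\sigma)^{m/4}\le e^{-cmR}.
\]
Insert this in \eqref{cm} and \eqref{fern}, and note that $mR\le CR^{2d-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $Z$ in the form
\[
Z=\tau\int_0^1\Lambda'_{\gamma_{h_0+s\lambda v}}[v]\,ds.
\]
This shows that $Z$ is a Lipschitz function of the allowed pair $(\lambda,v)\in\RR\times L^\infty$, uniformly in the medium. The allowed pairs have a $Ce^{-R}$-net consisting of at most $Ce^R\Nn(\Vv,\norm\cdot_\infty,e^{-R})$ allowed pairs. This net does not depend on the medium. By \eqref{m}, it has at most $e^{c_1mR/2}$ points if the constant in (iii) is small and $R$ is large.

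By Lemmas \ref{lem:typical} and \ref{lem:smallball}, $\norm Z_{\HH_r}>t^4=e^{-R/2}$ at every point of the net, except on a set of media of $\QQ$-probability at most
\[
\tfrac12R^{-A}+Ce^{-c_1mR/2}\le R^{-A}.
\]
Outside this set, $\norm Z_{\HH_r}\ge e^{-R/2}-Ce^{-R}\ge e^{-R}$ for every allowed pair.
\end{proof}

\subsection{Proof of Theorem \ref{thm:voxel}}

Let $\Vv$ be the unit sphere, for the supremum norm, of the space of voxel functions, and put $R=n^{1/(2d-2)}(\log n)^{5/2}$. Since $n^{1/d}\le R^2$, conditions (i) and (ii) and the bound on $\TV(h_0)$ hold for any exponent $A\ge3$ and large $n$. The entropy in (iii) is at most $2nR$, and
\[
n=\frac{R^{2d-2}}{(\log n)^{5d-5}}=o\Big(\frac{R^{2d-2}}{(\log R)^{5d-6}}\Big).
\]
Theorem \ref{thm:main}, applied with the exponent $2dA$, proves part A.

For part B, let $n$ be large and choose $k\asymp n^{1/(2d-2)}$ such that $\pi_k$ has rank less than $n$. Then $\pi_k\Lambda'_{\gamma_{h_0}}[v]=0$ for some $v\in\Vv$. Lemma \ref{lem:forward} gives $\norm{\Lambda'_{\gamma_{h_0}}[v]}_{\HH_r}\le Ce^{-k}$. Take $h=h_0+\lambda v$ and let $\lambda\to0$.

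For part C, the products $\nabla u_{1,f}\cdot\nabla u_{1,f'}$ with $|f|_\star,|f'|_\star\le1$ are uniformly analytic near $\overline{D_0}$. On a fixed finite partition of $D_0$, they are within $Ce^{-k}$ of piecewise polynomials of degree $k$. These piecewise polynomials form a space of dimension at most $Ck^d$. For a suitable $k\asymp n^{1/d}$, some $v\in\Vv$ is orthogonal to that space. By \eqref{deriv},
\begin{equation}\label{flat}
\norm{\Lambda'_1[v]}_{\HH_r}\le C\exp(-cn^{1/d}),
\end{equation}
and we conclude as before. In B and C, bounded values of $n$ are covered by the Lipschitz continuity of $\gamma\mapsto\Lambda_\gamma$.\qed

\subsection{Posterior asymptotics}

\begin{proof}[Proof of Theorem \ref{thm:post}]
We apply Theorem \ref{thm:main} with $A=4$, $R=L^\varsigma$ and
\[
\Vv=\Big\{\frac{h-h_0}{\norm{h-h_0}_\infty}:h\in\Ff,\ \norm{h-h_0}_\infty\ge\eps\Big\}.
\]
In cases (a) and (b) we have $n^{1/d}\le L^2$, and the entropy in (iii) is at most $2nR$ and $n\log3$ respectively.

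In case (c), expand in a Fourier series on a cube containing $D$ and truncate at frequency $N=(4L)^{1/s}\le CL^2$. Each $v\in\Vv$ is within $2\eps^2$ in $C^1$ of a trigonometric polynomial with frequencies at most $N$. Bernstein's inequality gives $\norm{\nabla v}_\infty\le CN$, and the entropy in (iii) is at most $CL^{d/s}R$. Recall that $d/s<2d-2$.

In every case the hypotheses of Theorem \ref{thm:main} therefore hold if $\varsigma<1$ is close enough to $1$. Outside a set of media of probability $R^{-4}\le1/L$, we obtain
\begin{equation}\label{inverse}
\norm{h-h_0}_\infty\le\max\big(\eps,\ e^{L^\varsigma}\norm{\Lambda_{\gamma_h}-\Lambda_{\gamma_{h_0}}}_{\HH_r}\big),\qquad h\in\Ff.
\end{equation}

It remains to show contraction for the forward map, which we do by the testing argument used in \cite{AN}. By Lemma \ref{lem:forward} and Gaussian concentration, the estimator $\hat\Lambda=\pi_LY$ satisfies
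\[
P_\eps^h\big(\norm{\hat\Lambda-\tilde\Lambda_{\gamma_h}}_{\HH_r}>4\eps L^d\big)\le e^{-4L^{2d}}\qquad\text{for all admissible }h.
\]
Apply Jensen's inequality to the prior restricted to $\{\norm{h-h_0}_\infty\le\eps\}$. By \eqref{mass}, under $P_\eps^{h_0}$,
\[
\log\int\frac{dP_\eps^h}{dP_\eps^{h_0}}\,d\Pi(h)\ge-L^{2d}-C+G,
\]
where $G$ is a centred Gaussian variable with variance at most $C$. Let $\mathcal A$ be the event that this logarithm is at least $-2L^{2d}$ and that $\norm{\hat\Lambda-\tilde\Lambda_{\gamma_{h_0}}}_{\HH_r}\le4\eps L^d$. Then $P_\eps^{h_0}(\mathcal A^c)\le C/L$.

Let $S=\{h:\norm{\Lambda_{\gamma_h}-\Lambda_{\gamma_{h_0}}}_{\HH_r}>8\eps L^d\}$. By Fubini's theorem,
\[
E_\eps^{h_0}\big[1_{\mathcal A}\Pi(S\mid Y)\big]\le e^{2L^{2d}}\sup_{h\in S}P_\eps^h(\mathcal A)\le e^{-2L^{2d}}.
\]
Markov's inequality and \eqref{inverse} give the contraction statement. The assertion about the posterior mean follows because $\Ff$ is bounded. In case (b), distinct elements of $\Ff$ are at distance $M$.
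\end{proof}

\subsection{Proof of the lower bound Theorem \ref{thm:lower}}

Compare the law of $Y$ with the uniform mixture of the laws centred at the points of an $\eps$-net of $\{\tilde\Lambda_\gamma:\gamma\in\Gamma\}$, as in \cite{YB}. By the upper bound in Theorem \ref{thm:entropy}, the mutual information under any prior satisfies $I(h;Y)\le CL^{2d-1}$.

Suppose an event has probability at most $p<1$ when $h$ and $Y$ are drawn independently from their marginals. By the data processing inequality, its probability under the joint law is at most
\[
\frac{I(h;Y)+\log2}{\log(1/p)}.
\]
Take $p=(2\eps^\kappa)^n$ in part A and $p=2^{-n}$ in part B.

For part C let $h_1=\eps^{2/3}v$, with $v$ from \eqref{flat}. Then
\[
\norm{\tilde\Lambda_{\gamma_{h_1}}}_{\HH_r}\le C\exp(-cn^{1/d})+C\eps^{4/3}=o(\eps).
\]
The Kullback--Leibler divergence between the two laws is $\norm{\tilde\Lambda_{\gamma_{h_1}}}_{\HH_r}^2/(2\eps^2)$, and Pinsker's inequality completes the proof.\qed

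\appendix
\section{Two sublevel set estimates}

\begin{lemma}\label{lem:cartan}
Let $W\subset\mathbb C^j$ be a product of bounded convex planar domains. Let $W'\subset W$ be compact, and let $I\subset W\cap\RR^j$ be a compact box with non-empty interior. There is $C=C(W,W',I)$ with the following property. If $k\ge1$ and $F$ is holomorphic on $W$, with $\sup_W|F|\le e^k$ and $\sup_{W'}|F|\ge e^{-k}$, then
\[
\big|\{x\in I:|F(x)|<\epsilon^{Ck}\}\big|\le\epsilon|I|,\qquad0<\epsilon\le1/2.
\]
\end{lemma}

\begin{proof}
For $j=1$ this is Cartan's minimum modulus estimate \cite[Lecture 11]{Le}, transferred from the disc by a conformal map. In general, apply it with $\epsilon=1/2$ in one coordinate after another. This gives a point $x^*\in I$ with $|F(x^*)|\ge e^{-Ck}$. For $x\in\partial I$, the function $z\mapsto F(x^*+z(x-x^*))$ is holomorphic on a fixed neighbourhood of $[0,1]$. Apply the case $j=1$ to these functions and integrate in polar coordinates about $x^*$.
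\end{proof}

\begin{lemma}\label{lem:quad}
Let $y_1,\dots,y_m$ belong to a real Hilbert space, and suppose that $z\mapsto\sum z_iy_i$ has at least $m'$ singular values no smaller than $\sigma$. Let $X_1,\dots,X_m$ be independent and uniform on $[0,1]$. Then, for arbitrary vectors $T_0,\dots,T_m$ and every $\epsilon>0$,
\[
\Pr\Big(\Big\|T_0+\sum_i(X_iT_i+X_i^2y_i)\Big\|\le\epsilon\Big)\le2(Cm\epsilon/\sigma)^{m'/2},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Project onto the first $m'$ left singular vectors. The $y_i$ become the columns of an $m'\times m$ matrix $\mathsf M$ that has a right inverse of norm at most $1/\sigma$. Choose a square submatrix $\mathsf M_J$ whose determinant has maximal modulus. By Cramer's rule the entries of $\mathsf M_J^{-1}\mathsf M$ have modulus at most $1$, so $\norm{\mathsf M_J^{-1}}\le m/\sigma$.

Apply $\mathsf M_J^{-1}$ and condition on the $X_i$ with $i\notin J$. It then suffices to bound $\Pr(|V|\le\epsilon')$, where $\epsilon'=m\epsilon/\sigma$ and
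\[
V=v_0+\sum_{i\in J}(X_iv_i+X_i^2e_i)\in\RR^J
\]
for some fixed vectors $v_i$. Van der Corput's estimate
\[
\Big|\int_0^1e^{i(ax+bx^2)}dx\Big|\le C|b|^{-1/2}
\]
holds uniformly in $a\in\RR$. With $G$ an independent standard Gaussian vector in $\RR^J$, it gives
\[
\Pr(|V|\le\epsilon')\le2Ee^{-|V|^2/(2\epsilon'^2)}=2Ee^{iG\cdot V/\epsilon'}\le2\prod_{j\in J}CE|G_j/\epsilon'|^{-1/2}\le2(C\epsilon')^{m'/2}.\qedhere
\]
\end{proof}

\end{document}
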